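\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{CO}[theorem]{Corollary}
\newtheorem{LE}[theorem]{Lemma}
\newtheorem{CN}[theorem]{Conjecture}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{DEF}[theorem]{Definition}
\newcommand{\zL}{\mathcal L}
\newcommand{\zP}{\mathcal P}
\newcommand{\zQ}{\mathcal Q}

\begin{document}

\centerline{\bf DISJOINT PATHS AND GRAPH MINORS IN LOGARITHMIC SPACE}
\bigskip\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\centerline{\bf ABSTRACT}
\begin{quote}
Robertson and Seymour proved that, for fixed $k$, the $k$ disjoint paths problem can be solved in polynomial time, and deduced the same for membership in any minor-closed class of graphs. Algorithms using only logarithmic space have been found for special classes, such as graphs of bounded tree-width and graphs of bounded genus. We prove that the $k$ disjoint paths problem can be solved in deterministic logarithmic space for every fixed $k$. It follows that every minor-closed class can be recognized in logarithmic space.

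The algorithm rests on a structural theorem. For every two small vertex sets that can be joined by disjoint paths as in Menger's theorem, fix one such set of paths arbitrarily. Then every solvable instance has a solution made of a bounded number of edges and subpaths of the fixed paths. The proof adapts the analysis of societies and transactions of Kawarabayashi, Thomas and Wollan. It uses the vital linkage theorem, but no walls or embeddings.
\end{quote}

\section{Introduction}

Graphs are finite, simple and undirected. An instance of the $k$ DISJOINT PATHS PROBLEM is a graph $G$ with pairwise disjoint sets of vertices $\{s_1,t_1\},\dots,\{s_k,t_k\}$. A solution consists of disjoint paths $P_1,\dots,P_k$, where $P_i$ joins $s_i$ to $t_i$. A \emph{logspace} algorithm is a deterministic algorithm with read-only input, write-only output and a working memory whose size is logarithmic in the size of the input. We ask how much memory is needed to find disjoint paths, or to test for a fixed minor.

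The corresponding question about time was answered by Robertson and Seymour~\cite{RS13}.

\begin{theorem}\label{thm:RS}
For every $k$, the $k$ disjoint paths problem can be solved in polynomial time.
\end{theorem}

For space, even one path is difficult. That case is the theorem of Reingold~\cite{Rei}.

\begin{theorem}\label{thm:rei}
There is a logspace algorithm that, given two vertices of a graph, outputs a path between them or reports that there is none.
\end{theorem}

Together with the work of Allender and Mahajan~\cite{AM}, this puts planarity testing in logspace. Elberfeld, Jakoby and Tantau~\cite{EJT} proved logspace versions of the theorems of Bodlaender and Courcelle. Their results handle disjoint paths in graphs of bounded tree-width, and every minor-closed class that excludes a planar graph. Elberfeld and Kawarabayashi~\cite{EK} treated embeddability in a fixed surface, and Datta, Nimbhorkar, Thierauf and Wagner~\cite{DNTW} decomposed graphs with no $K_5$ or no $K_{3,3}$ minor in logspace. For two disjoint paths there is the parallel algorithm of Khuller, Mitchell and Vazirani~\cite{KMV}.

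Each of these results depends on an explicit description of the graphs concerned, and the general case has remained open. To our knowledge, no logspace algorithm was known for three disjoint paths or for $K_6$ minors.

\subsection{The Logspace Disjoint Paths Theorem}

We settle the general case.

\begin{theorem}\label{thm:main}
For every $k$ there is a logspace algorithm that outputs a solution to a given instance of the $k$ disjoint paths problem, or reports that there is none.
\end{theorem}

The case $k=1$ is already complete for logspace~\cite{CM}, so this determines the complexity of the problem for every fixed $k$.

Theorem~\ref{thm:main} follows from a statement that involves no computation. Here is an informal version; the precise one is Theorem~\ref{thm:pieces}. Let $\theta$ be large compared with $k$. For every two sets $X,Y$ of the same size, at most $\theta$, let an adversary choose $|X|$ disjoint paths from $X$ to $Y$ if such paths exist. We have no control over which vertex of $X$ is joined to which vertex of $Y$. Nevertheless, every solvable instance has a solution consisting of a bounded number of pieces, each an edge or a subpath of a chosen path. We show that such choices can be made in logspace. A piece then has a name of logarithmic length, and the algorithm tries all bounded lists of names.

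\subsection{In the context of the Graph Minors series}

The proof of Theorem~\ref{thm:RS} in~\cite{RS13,RS22} deletes irrelevant vertices one after another until the tree-width is small. The running time has been reduced to quadratic~\cite{KKR} and then to almost linear~\cite{KPS}, and the dependence on $k$ is studied in~\cite{CGKTW}. These algorithms keep a record of a graph that changes many times, which a logspace algorithm cannot do.

Our method comes from the proof of the excluded minor structure theorem by Kawarabayashi, Thomas and Wollan~\cite{KTW}. They study a \emph{society}, that is, a graph with a cyclically ordered boundary, by means of the following alternative. Either there is a large \emph{transaction}, a set of disjoint paths between two segments of the boundary, or the society is essentially linear. A large transaction is made monotone and turned into a strip, and this can happen only a bounded number of times. They also show how to reroute a transaction so that part of it follows a linkage given in advance.

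We apply the same alternative with a part of the unknown solution in the role of the boundary. A large transaction lets us lay one more stretch of the solution alongside the stretches already found. If there is no large transaction, then the adversary's paths run along these stretches, and we reroute the solution onto them. We take the idea from~\cite{KTW} but use none of its theorems.

Several other ingredients have precedents. The cut-and-paste argument of Lemma~\ref{lem:pump} is of a kind used in~\cite{RS21}. Moving paths between parallel tracks, as in Lemmas~\ref{lem:shift} and~\ref{lem:router}, is familiar from~\cite{BMM,FKMPW}. Lemma~\ref{lem:exchange} is a form of Pym's linkage theorem~\cite{Pym}, proved by the proposal algorithm of Gale and Shapley~\cite{GS}. The use of bridges in Lemma~\ref{lem:menger} follows the parallel algorithm of Khuller and Schieber~\cite{KS}.

\subsection{Algorithmic applications}

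\begin{CO}\label{cor:apps}
Each of the following can be decided in logspace:
\begin{itemize}
\item[\rm(i)] for fixed $k$, whether $k$ given pairs of vertices can be joined by edge-disjoint paths;
\item[\rm(ii)] for a fixed graph $H$, whether a given graph contains a subdivision of $H$, and whether it has an $H$ minor;
\item[\rm(iii)] for a fixed minor-closed class, whether a given graph belongs to it.
\end{itemize}
\end{CO}

For example, linklessly embeddable graphs and knotlessly embeddable graphs can be recognized in logspace. The constant in our space bound grows very quickly with $k$, and we make no improvement to the known running times.

\section{Notation and the full statement of the structural theorem}

\subsection{Linkages and path systems}

A \emph{linkage} is a set of disjoint paths, which we identify with their union. Its \emph{order} is the number of paths, and its \emph{terminals} are their ends. Two linkages are \emph{equivalent} if they join the same pairs of vertices. If $|X|=|Y|$, an \emph{$X$--$Y$ linkage} is a linkage whose paths have $X$ as their set of first vertices and $Y$ as their set of last vertices. In such a linkage each vertex of $X\cap Y$ forms a path by itself.

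\begin{DEF}
A \emph{path system} in $G$ is a set $\zP$ of paths that is closed under taking subpaths and contains every path with at most one edge. It is \emph{$\theta$-complete} if, whenever $|X|=|Y|\le\theta$ and $G$ has an $X$--$Y$ linkage, some $X$--$Y$ linkage consists of members of $\zP$. The \emph{cost} of a path is the least $m\ge1$ such that the path is a concatenation of $m$ members of $\zP$. The cost of a linkage is the sum of the costs of its paths.
\end{DEF}

\begin{theorem}\label{thm:pieces}
For every $k\ge1$ there are integers $\theta^*$ and $c$ with the following property. If $\zP$ is a $\theta^*$-complete path system in a graph $G$, then every linkage of order $k$ in $G$ is equivalent to a linkage of cost at most $c$.
\end{theorem}

Prescribing single paths would not suffice. In a long ladder, the edges and the subpaths of a zigzag spanning path form a $1$-complete system. The two sides of the ladder form a linkage equivalent to no other, and its cost is unbounded.

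The constants given by our proof are towers of exponentials. We expect that much less is needed.

\begin{CN}
Theorem~\ref{thm:pieces} holds with $\theta^*$ and $c$ at most exponential in a polynomial of $k$.
\end{CN}

\subsection{The Replacement Theorem}

\begin{DEF}
Let $\zL$ be a linkage and $S$ a subpath of $\zL$. We call $S$ \emph{$\mu$-dispensable} if some linkage equivalent to $\zL$ is obtained by concatenating at most $\mu$ paths in all, each of which is either a member of $\zP$ or a subpath of $\zL$ having no edge in $S$.
\end{DEF}

The members of $\zP$ are allowed to use edges of $S$. Every subpath of a $\mu$-dispensable path is $\mu$-dispensable. Theorem~\ref{thm:pieces} will follow quickly from the next statement.

\begin{theorem}\label{thm:replace}
For every $k\ge1$ there are integers $\theta^*,n,\mu$ with the following property. Let $\zP$ be a $\theta^*$-complete path system in $G$, let $\zL$ be a linkage of order $k$, and let $R$ be a subpath of $\zL$ containing no terminal. Let $S_1,\dots,S_n$ be subpaths that partition the vertex set of $R$ and occur on $R$ in this order. Then some $S_i$ is $\mu$-dispensable.
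\end{theorem}

Until the end of its proof, $G,\zP,\zL,k,R$ and $S_1,\dots,S_n$ keep these meanings, and $Z$ denotes the set of terminals of $\zL$.

\subsection{Vital linkages and lean tree-decompositions}

We need two published theorems besides Theorem~\ref{thm:rei}. A linkage in a graph is \emph{vital} if it contains every vertex and is equivalent to no other linkage. The first theorem is due to Robertson and Seymour~\cite{RS21}.

\begin{theorem}\label{thm:vital}
For every $k$ there is an integer $w=w(k)\ge2$ such that every graph with a vital linkage of order $k$ has tree-width less than $w-1$.
\end{theorem}

The \emph{adhesion} of an edge of the tree in a tree-decomposition is the number of vertices common to the bags at its ends. The second theorem is a variant of a theorem of Thomas~\cite{Tho}, given by Carmesin, Diestel, Hamann and Hundertmark~\cite{CDHH}.

\begin{theorem}\label{thm:lean}
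For every $\theta\ge1$, every graph has a tree-decomposition in which all adhesions are less than $\theta$ and the following holds. Let $t,t'$ be nodes, possibly equal, and let $X,Y$ be subsets of their respective bags with $|X|=|Y|\le\theta$. Then either the graph has an $X$--$Y$ linkage, or some edge of the tree between $t$ and $t'$ has adhesion less than $|X|$.
\end{theorem}

\subsection{Strips}

The following structure describes several stretches of $\zL$ that run side by side.

\begin{DEF}
A \emph{strip of width $r$ and length $\ell$} consists of the following.
\begin{itemize}
\item Disjoint paths $R_1,\dots,R_r$, the \emph{rails}, where $R_1$ is a subpath of $R$. Each rail is either a subpath of $\zL$, or is disjoint from $\zL$ and has cost at most $3^r$. In the second case it is \emph{vacant}.
\item For each $a$, subpaths $R_a^1,\dots,R_a^\ell$, the \emph{segments}, which partition the vertex set of $R_a$ and occur on it in this order.
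\item For each $a\ge2$ an index $p(a)<a$, and for each $i\le\ell$ a path $C_a^i$ from $R_a^i$ to $R_{p(a)}^i$, called a \emph{rung}. The rungs are pairwise disjoint and have cost at most $3^r$. No edge or internal vertex of a rung belongs to $\zL$ or to a rail.
\end{itemize}
The strip is \emph{full} if no rail is vacant. Its $i$th \emph{window} $V_i$ is the union of the segments $R_a^i$ and the rungs $C_a^i$. The \emph{tree of the strip} has vertices $1,\dots,r$ and edges $\{a,p(a)\}$. The \emph{graph of the strip} is the union $\Gamma$ of $\zL$, the rails and the rungs.
\end{DEF}

The windows are disjoint and connected, and reversing their numbering gives another strip. A path in $\Gamma$ can enter or leave a rung only at an end of the rung. Consequently:
\begin{itemize}
\item[$(*)$] Every path in $\Gamma$ is a concatenation of members of $\zP$ and subpaths of $\zL$, the number of which is bounded in terms of $r$ and $\ell$.
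\end{itemize}
In the lemmas about strips, \emph{dispensable} means $\mu$-dispensable for some $\mu$ that depends only on $k$ and on the width and length of the strip. By $(*)$, a segment of $R_1$ is dispensable if it is disjoint from some linkage in $\Gamma$ that is equivalent to $\zL$.

\section{Excluding a long chain of separations}

This section reduces Theorem~\ref{thm:replace} to the case in which many of the paths $S_i$ meet one highly connected set. A \emph{separation} of $G$ is a pair $(A,B)$ with $A\cup B=V(G)$ and no edge between $A\setminus B$ and $B\setminus A$. Its \emph{order} is $|A\cap B|$.

\begin{LE}\label{lem:pump}
Let $\zP$ be $s$-complete and let $M>(s+1)^s$. Let $(A_1,B_1),\dots,(A_M,B_M)$ be separations of order $s$ such that $A_j\subseteq A_{j+1}$ and $B_j\supseteq B_{j+1}$ for $j<M$, and $Z\subseteq A_j\cap B_j$ for all $j$. Suppose that $G$ has an $(A_1\cap B_1)$--$(A_M\cap B_M)$ linkage. For each $j<M$ let $S'_j$ be a subpath of $\zL$ with all its vertices in $A_{j+1}\setminus A_j$. Then some $S'_j$ is $3s$-dispensable.
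\end{LE}

\begin{proof}
Choose the linkage to consist of members $Q_1,\dots,Q_s$ of $\zP$. Each $Q_a$ meets each $A_j\cap B_j$ in exactly one vertex $q_a^j$. The vertices of $Q_a$ before $q_a^j$ lie in $A_j\setminus B_j$, and those after it lie in $B_j\setminus A_j$.

Let $\zL_j$ be the subgraph formed by the edges of $\zL$ with both ends in $A_j$. Its components are paths with both ends in $A_j\cap B_j$. The \emph{type} of $j$ records, for each $a$, whether $q_a^j$ is outside $\zL_j$, is an internal vertex of a component, or is an end of a component. In the last case it also records the index $b$ such that $q_b^j$ is the other end. There are at most $(s+1)^s$ types, so some $i<j$ have the same type.

Extend each component of $\zL_i$ at both ends, along the paths $Q_a$, as far as $A_j\cap B_j$. This gives disjoint paths in $G[A_j]$ that join the same pairs as the components of $\zL_j$. Suppose that $q_a^j$ is an internal vertex of one of the new paths. Then $q_a^j=q_a^i$, and it is internal in $\zL_i$. Since the types agree, it is internal in $\zL_j$. Thus the new paths meet the rest of $\zL$ only at their ends, and substituting them for the components of $\zL_j$ gives a linkage equivalent to $\zL$.

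This linkage consists of at most $s$ components of $\zL_i$, at most $s$ members of $\zP$, and at most $s$ subpaths of $\zL$ with no edge in $\zL_j$. Every edge of $S_i'$ belongs to $\zL_j$ and not to $\zL_i$. Hence $S_i'$ is $3s$-dispensable.
\end{proof}

\begin{LE}\label{lem:linked}
For all $\theta,h\ge1$ there is an integer $n=n(k,\theta,h)$ such that, if $\zP$ is $(\theta+2k)$-complete, then one of the following holds.
\begin{itemize}
\item[\rm(i)] One of $S_1,\dots,S_n$ is $3(\theta+2k)$-dispensable.
\item[\rm(ii)] Some set $W\subseteq V(G)$ meets at least $h$ of $S_1,\dots,S_n$, and $G$ has an $X$--$Y$ linkage for all $X,Y\subseteq W$ with $|X|=|Y|\le\theta$.
\end{itemize}
\end{LE}

\begin{proof}
Let $M=(\theta+2k+1)^{\theta+2k}+1$, $g=(2M)^\theta$ and $n=(2h)^{2g+1}$. Apply Theorem~\ref{thm:lean} to $G-Z$, and let $T$ be the tree. A bag that meets $h$ of the paths $S_i$ satisfies (ii), so assume there is no such bag.

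Let $\tau_i$ be the subtree of nodes whose bags meet $S_i$. Each node lies in fewer than $h$ of these subtrees, and $\tau_i$ meets $\tau_{i+1}$. Root $T$. For a node $t$, let $T_t$ be the subtree rooted at $t$, and let $m(t)$ count the indices $i$ with $\tau_i\subseteq T_t$. The indices $i$ with $t\notin\tau_i$ form at most $h$ intervals, and the subtrees belonging to one interval lie in one component of $T-t$. So if $m(t)\ge2h$, some child $t'$ of $t$ has $m(t')\ge(m(t)-h)/h\ge m(t)/(2h)$.

Descend from the root through such children. For $0\le j\le g$, let $v_j$ be the first node reached with $m(v_j)\le n/(2h)^{2j}$. Then $m(v_j)>n/(2h)^{2j+1}$, and therefore $m(v_j)-m(v_{j+1})\ge h$ for $j<g$. Fewer than $h$ of the subtrees contain $v_{j+1}$. It follows that some $\tau_i$ is contained in $T_{v_j}$ and is disjoint from $T_{v_{j+1}}$.

Call the path of $T$ from $v_j$ to $v_{j+1}$ a \emph{stretch}, and call the least adhesion of its edges its \emph{value}. A sequence of $(2M)^\theta$ terms taking at most $\theta$ values has a block of consecutive terms in which the least value occurs at least $2M$ times. Indeed, if the least value of the whole sequence occurs fewer than $2M$ times, then some $(2M)^{\theta-1}$ consecutive terms avoid it, and induction applies. Take such a block of stretches, with least value $s_0<\theta$. From every second stretch of value $s_0$ in the block, choose an edge of adhesion $s_0$. This gives edges $e_1,\dots,e_M$ in descending order, with a whole stretch between any two of them and no edge of smaller adhesion between $e_1$ and $e_M$.

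Let $B_j$ be the union of $Z$ and the bags below $e_j$, and let $A_j$ be the union of $Z$ and the other bags. These are nested separations of $G$ of order $s_0+|Z|$, and each set $A_{j+1}\setminus A_j$ includes the vertices of some $S_i$. Theorem~\ref{thm:lean}, together with the one-vertex paths in $Z$, provides an $(A_1\cap B_1)$--$(A_M\cap B_M)$ linkage. Lemma~\ref{lem:pump} now gives (i).
\end{proof}

\section{Wide strips yield a vacant rail}

A vacancy on any rail can be moved to $R_1$, and a strip that is wide enough can be given a vacancy. We prove these statements in turn. The first is formulated for an arbitrary linkage because the second needs it in that form.

\begin{LE}\label{lem:shift}
Consider a strip of width $r$ and length at least $2r+1$. Let $\zL'$ be a linkage that contains no edge or internal vertex of a rung. Suppose that each rail is a subpath of $\zL'$ or is disjoint from $\zL'$, and that at least one is disjoint from $\zL'$. Then the union of $\zL'$, the rails and the rungs includes a linkage equivalent to $\zL'$ and disjoint from $R_1^{r+1}$.
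\end{LE}

\begin{proof}
In the tree of the strip, take a shortest path $a_0,a_1,\dots,a_s=1$ such that $R_{a_0}$ is disjoint from $\zL'$. Then $s<r$, and $R_{a_1},\dots,R_{a_s}$ are subpaths of $\zL'$. For $j=1,\dots,s$ in turn, divert the path that uses $R_{a_j}$. It leaves by the rung to $R_{a_{j-1}}$ in window $j$, follows $R_{a_{j-1}}$, and returns by the corresponding rung in window $2r+2-j$. This frees $R_{a_j}$ throughout windows $j+1,\dots,2r+1-j$, which is all that the next diversion requires. At the end $R_1^{r+1}$ is free.
\end{proof}

In particular, if a strip of width $r$ and length at least $2r+1$ has a vacant rail, then a segment of $R_1$ is dispensable.

\begin{LE}\label{lem:wide}
Let $w=w(k)$. In a full strip of width $w$ and length $2w^2+4w+3$, some segment of $R_1$ is dispensable.
\end{LE}

\begin{proof}
Choose indices $i_0<i_1<\dots<i_{w+1}$ with exactly $2w+1$ windows between any two consecutive ones. Call each such run of $2w+1$ windows a \emph{gap}. Let $J$ be the union of $\zL$ and the rungs in windows $i_1,\dots,i_w$. Obtain $J'$ from $J$ by contracting each segment in these $w$ windows to a vertex and each of these rungs to an edge. Then $\zL$ becomes a linkage $\zL_0$ of order $k$ that contains every vertex of $J'$.

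In $J'$, consider the unions of one of the $w$ rails with one of the $w$ contracted windows. They are connected and pairwise intersect, and no set of fewer than $w$ vertices meets them all. Hence $J'$ has tree-width at least $w-1$. By Theorem~\ref{thm:vital}, $J'$ has a linkage $\zL_0'\ne\zL_0$ equivalent to $\zL_0$.

The linkage $\zL_0'$ must use a rung edge. At an end of that edge it omits one of the two rail edges, and the omitted edge leads into a gap. Every rail vertex in this gap has degree two in $J'$ and is not a terminal. So within the gap each rail is contained in $\zL_0'$ or is disjoint from it, and at least one is disjoint from it.

Undoing the contractions turns $\zL_0'$ into a linkage $\zL'$ in $J$ that is equivalent to $\zL$. No edge or internal vertex of a rung in the gap belongs to $J$. We may therefore apply Lemma~\ref{lem:shift} to $\zL'$ and the part of the strip in the gap. The resulting linkage lies in $\Gamma$ and misses a segment of $R_1$.
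\end{proof}

\section{Finding a transaction}

Here we prove the alternative described in the introduction, and show that a large transaction adds a rail. Throughout this section and the next, fix a full strip of width $r$ and length $\ell$ with graph $\Gamma$. Fix also a linkage $\zQ$ whose paths belong to $\zP$ and have both ends in $\Gamma$.

\begin{DEF}
A \emph{step} is a subpath of $\zQ$ with at least one edge, with both ends in $\Gamma$ and with no internal vertex in $\Gamma$. Let $I\subseteq\{1,\dots,\ell\}$ be an interval, and call $V_i$ a \emph{window of $I$} if $i\in I$.

A \emph{transaction out of $I$} is a set of steps, none of them an edge of $\Gamma$, such that each has a \emph{near end} in a window of $I$ and a \emph{far end} in no window of $I$, and the near ends lie in distinct windows. Its \emph{order} is the number of steps.

The interval $I$ is \emph{$D$-local} if, for all $i\in I$, every step with one end in $V_i$ has its other end in a window $V_j$ with $|i-j|\le D$.
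\end{DEF}

Distinct steps are internally disjoint, and a vertex is an end of at most two steps.

\begin{LE}\label{lem:alt}
Let $m,N\ge1$, and let $I_0\subseteq\{2,\dots,\ell-1\}$ be an interval of size $(m+2)^{2N}$. Then either there is a transaction of order $N$ out of some interval, or for some $D\ge1$ there is a $D$-local interval of size $mD$ in $I_0$.
\end{LE}

\begin{proof}
Assume that the second outcome fails. We construct intervals $I_0\supseteq I_1\supseteq\dots\supseteq I_{2N}$ with $|I_s|=(m+2)^{2N-s}$. Given $I_s$ with $s<2N$, let $D=|I_s|/(m+2)$. The middle $mD$ indices of $I_s$ do not form a $D$-local interval. So for one of them, say $u_s$, some step has one end in $V_{u_s}$, and has its other end either in no window or in a window $V_v$ with $|v-u_s|>D$. This step is not an edge of $\Gamma$, because $1<u_s<\ell$. Let $I_{s+1}$ consist of the $D$ indices next to $u_s$ on the side of $v$, or on either side if there is no $v$.

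Let $I_{2N}=\{x\}$. The indices $u_s$ are distinct from each other and from $x$. The step chosen at $u_s$ ends in no window, or in a window on the other side of $x$. At least $N$ of the indices $u_s$ lie on the same side of $x$. Their steps form a transaction out of the part of $I_0$ on that side.
\end{proof}

\begin{LE}\label{lem:grow}
For every $\ell'\ge1$ there is an integer $N=N(k,r,\ell')$ with the following property. If there is a transaction of order $N$ out of an interval $I$, then there is a strip of width $r+1$ and length $\ell'$ in which every segment of the first rail includes a segment of $R_1$.
\end{LE}

\begin{proof}
Let $q=(2\ell')^2$ and $N=r(2q+2)(k+r)q$. Define the \emph{anchor} of a vertex $y$ of $\Gamma$ as follows. If $y$ belongs to $\zL$, it is its own anchor. If $y$ is an internal vertex of $C_a^i$, its anchor is the end of $C_a^i$ on $R_a$. The vertices with a given anchor $x$ form a path, consisting of $x$ and the interior of at most one rung. These paths are disjoint. A vertex lies in a window if and only if its anchor lies in that window.

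Keep $N/r$ steps of the transaction whose near ends have their anchors on one rail $R_b$, and extend each of them to the anchor of its near end. There are two cases.

Suppose first that $2q+2$ of the far ends have the same anchor. At most two of these steps end at the anchor itself. Hence $q$ of them have distinct far ends in the interior of a single rung, and this rung is in no window of $I$. Keep these $q$ paths, and let $P$ be the interior of that rung.

Otherwise at least $(k+r)q$ of the far ends have distinct anchors. Deleting from $\zL$ the vertices in the windows of $I$ leaves at most $k+r$ paths, so one of these, say $P$, contains $q$ of the anchors. Keep $q$ corresponding paths, and extend each to the anchor of its far end.

In both cases we have $q$ disjoint paths from $R_b$ to $P$, starting in distinct windows of $I$. Each has cost at most $2\cdot3^r+1\le3^{r+1}$, and none has an edge or internal vertex in $\zL\cup P$. Each meets only one window of $I$. By the theorem of Erd\H os and Szekeres~\cite{ES}, some $2\ell'$ of them, starting in windows $i_1<\dots<i_{2\ell'}$, have their ends on $P$ in monotone order.

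Restrict the old rails to windows $i_1,\dots,i_{2\ell'}$ and all windows in between. Divide them into $\ell'$ new segments so that the $j$th includes the old segments with indices $i_{2j-1}$ and $i_{2j}$. Let $R_{r+1}=P$ and $p(r+1)=b$. As the rungs of the $j$th new window take the old rungs of $V_{i_{2j}}$, together with the new path starting in $V_{i_{2j-1}}$. By monotonicity, $P$ can be directed and divided into $\ell'$ segments so that the $j$th contains the end of that path. The chosen rungs are pairwise disjoint. The rail $P$ is a subpath of $\zL$ in the second case, and is vacant and of cost at most $3^r$ in the first. This is the required strip.
\end{proof}

\section{Rooting a strip on a prescribed linkage}

We turn to the local outcome of Lemma~\ref{lem:alt}. The paths of $\zQ$ may meet the rails arbitrarily often, and may move back and forth along the strip. Our task is to transfer $\zL$ onto them while changing paths only a bounded number of times. The first lemma does this with one change per path.

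\begin{LE}\label{lem:exchange}
Let $\{A_1,\dots,A_r\}$ and $\{B_1,\dots,B_r\}$ be linkages, with a direction chosen on every path, such that each $A_i$ meets each $B_j$. Then there are a permutation $\sigma$ and $r$ disjoint paths, the $i$th of which is an initial subpath of $A_i$ followed by a final subpath of $B_{\sigma(i)}$.
\end{LE}

\begin{proof}
Let $B=B_1\cup\dots\cup B_r$. Place a pointer $x_i$ at the first vertex of $A_i$ in $B$. As long as some pointer $x_i$ precedes another pointer on the same path $B_j$, advance $x_i$ to the next vertex of $A_i$ in $B$. The position of the last pointer on $B_j$ never moves backwards. Therefore every vertex of $A_i\cap B_j$ that $x_i$ has left is followed on $B_j$ by a pointer.

The required advance is always possible. Otherwise every vertex of $A_i\cap B$ would be followed on its path $B_j$ by a pointer other than $x_i$. Since $A_i$ meets all $r$ paths $B_j$, there would be $r$ such pointers.

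When the process stops, there is exactly one pointer on each $B_j$. Follow $A_i$ as far as $x_i$, and continue along the path $B_j$ containing $x_i$. No vertex of $A_i$ before $x_i$ lies on any of the final subpaths used, so we obtain disjoint paths.
\end{proof}

A \emph{zone} is the union of some consecutive windows, together with the rail edges between them. A \emph{strand} of a zone is the part of a rail in the zone, or the nonempty interior of a rung in the zone. The strands partition the vertices of the zone, and a zone of $D$ windows has at most $2rD$ strands.

\begin{LE}\label{lem:router}
Let $U_1,\dots,U_{2r}$ be consecutive zones, and for $1\le j\le r$ let $O_j$ be a strand of $U_{2j}$. Then $\Gamma$ has disjoint paths $A_1,\dots,A_r$, with all their vertices in these zones, such that $O_j\subseteq A_j$ for all $j$ and the paths start at the first vertices of the $r$ rails in $U_1$, in some order.
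\end{LE}

\begin{proof}
We grow $r$ paths, one from each starting vertex, and finish one of them in each even zone. An unfinished path follows its current rail unless we specify otherwise. Let $O_j$ be part of the rail $R_a$, or the interior of a rung $C_a^i$.

If no unfinished path enters $U_{2j-1}$ on $R_a$, choose one that enters on a rail $R_b$ nearest to $R_a$ in the tree of the strip. The rails between $R_b$ and $R_a$ in the tree carry no unfinished path. So we can lead the chosen path over to $R_a$ through the first window of $U_{2j-1}$.

Now an unfinished path enters $U_{2j}$ on $R_a$. If $O_j$ is part of $R_a$, let this path run to the end of the zone. Otherwise let it turn into $C_a^i$ and traverse its interior. In either case it stops there, and we call it $A_j$.
\end{proof}

\begin{LE}\label{lem:local}
Let $m=2\,r!\,(4r+1)+1$. Suppose that the windows of a $D$-local interval of size $mD$ are grouped into $m$ zones of $D$ windows each. Suppose also that at least $2r(2rD)^{2r}$ paths of $\zQ$ have one end in the central zone and the other end in none of the zones. Then some segment of $R_1$ is dispensable.
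\end{LE}

\begin{proof}
A step from any zone other than the first or last ends in the same zone or an adjacent one. So each of the given paths, followed from the central zone, reaches the first or the last zone before it meets any vertex of $\Gamma$ outside the zones. By reversing the numbering if necessary, we may assume that $r(2rD)^{2r}$ of them reach the last zone without having visited the first.

Divide the zones after the central one into $r!$ consecutive groups of $4r+1$ zones, called \emph{sites}. For each site, each of these paths has a subpath from the first zone of the site to its last zone whose other vertices in $\Gamma$ lie in the zones strictly between. Choose one such subpath, and call it a \emph{pass}. The passes of one site are disjoint. Passes of different sites are also disjoint, since two intersecting subpaths of a path share an end of one of them, and that end lies in $\Gamma$.

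\begin{claim}
For each site there are $r$ disjoint paths that join the first vertices of the rails in the site to their last vertices in the site, in some order. Each is the concatenation of a path of $\Gamma$ within the first $2r$ zones of the site, a subpath of a pass of the site, and a path of $\Gamma$ within its last $2r$ zones.
\end{claim}

To prove the claim, let the zones of the site be $U_1,\dots,U_{4r+1}$, and direct the passes from $U_1$ to $U_{4r+1}$. Every pass meets all of these zones. Its \emph{tail}, the part after its last vertex in $U_{2r+1}$, meets all of $U_{2r+2},\dots,U_{4r+1}$. For each pass, choose a strand that it meets in each of $U_2,U_4,\dots,U_{2r}$, and a strand that its tail meets in each of $U_{2r+2},U_{2r+4},\dots,U_{4r}$. There are at most $(2rD)^{2r}$ possible lists of strands, so some $r$ passes $B_1,\dots,B_r$ have the same list.

Lemma~\ref{lem:router} gives disjoint paths $A_1,\dots,A_r$ in the first $2r$ zones, starting at the first vertices of the rails, each of which meets every $B_j$. Applied with the numbering reversed, it gives disjoint paths $A_1',\dots,A_r'$ in the last $2r$ zones, starting at the last vertices of the rails, each of which meets the tail of every $B_j$.

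Apply Lemma~\ref{lem:exchange} to the paths $A_i$ and $B_j$, and let $B_j'$ be the final subpath of $B_j$ that is used. It begins in one of the first $2r$ zones, and so it includes the tail of $B_j$. We may therefore apply Lemma~\ref{lem:exchange} again, to the paths $A_i'$ and the reversals of the paths $B_j'$. This gives disjoint paths from the last vertices of the rails to the first vertices of the paths $B_j'$. Add the initial subpaths of the $A_i$ from the first application. These are disjoint from all $A_i'$, and each meets $B_1'\cup\dots\cup B_r'$ only in its last vertex. This proves the claim.

The paths of the claim define a permutation of the rails for each site. Compose these permutations in the order of the sites. Among the $r!+1$ partial products, including the empty one, two are equal. Hence the product over some nonempty run of consecutive sites is the identity.

In every site of this run, replace the rails by the paths of the claim, keeping the rail edges between consecutive sites. For each rail, the two ends of its removed part are again joined to each other. The new paths are disjoint, and they meet $\Gamma$ only in the sites of the run. We thus obtain a linkage equivalent to $\zL$. By $(*)$ it is a concatenation of members of $\zP$ and subpaths of $\zL$, the number of which is bounded in terms of $k$, $r$ and $\ell$. None of these subpaths of $\zL$ has an edge in the middle zone of a site of the run. Every segment of $R_1$ in such a zone is therefore dispensable.
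\end{proof}

\section{The proofs of Theorems \ref{thm:replace} and \ref{thm:pieces}}

It remains to choose the constants and to consider a strip of maximum width.

\begin{proof}[Proof of Theorem~\ref{thm:replace}]
Let $w=w(k)$ and $\ell_w=2w^2+4w+3$. For $r=w-1,\dots,1$, with $N$ as in Lemma~\ref{lem:grow}, define
$$m_r=2\,r!\,(4r+1)+1,\qquad N_r=N(k,r,\ell_{r+1}),\qquad \ell_r=2(m_r+2)^{2N_r}+2.$$
Thus $\ell_1\ge\dots\ge\ell_w$. Put
$$F=2w(2w\ell_1)^{2w},\qquad \theta=F\ell_1,\qquad \theta^*=\theta+2k,\qquad n=n(k,\theta,2\theta).$$
We will apply Lemmas~\ref{lem:shift}, \ref{lem:wide} and~\ref{lem:local} only to strips of width at most $w$ and length at most $\ell_1$. Choose $\mu\ge3\theta^*$ large enough for all these applications. All of these numbers depend only on $k$.

By Lemma~\ref{lem:linked} we may assume that there is a set $W$ as in outcome (ii) of that lemma, with $h=2\theta$. From every second path $S_i$ that meets $W$, \emph{mark} one vertex of $W$. There are at least $F\ell_1$ marked vertices, and between any two of them $R$ includes a whole path $S_i$. It thus suffices to find a $\mu$-dispensable subpath of $R$ that contains two marked vertices.

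Call a strip \emph{heavy} if every segment of its first rail contains at least $F$ marked vertices. Choose $r\le w$ maximum such that there is a full heavy strip of width $r$ and length $\ell_r$. Such a strip exists for $r=1$, with $R$ as its only rail. If $r=w$, then Lemma~\ref{lem:wide} completes the proof.

Let $r<w$. Form a set $X$ by taking $F$ marked vertices from each of the first $\ell_r/2$ segments of $R_1$, and form $Y$ in the same way from the remaining segments. Then $X,Y\subseteq W$ and $|X|=|Y|\le\theta$. Hence there is an $X$--$Y$ linkage $\zQ$, and we may choose it to consist of members of $\zP$. Apply Lemma~\ref{lem:alt} with $m_r$, $N_r$ and $I_0=\{2,\dots,\ell_r/2\}$.

If there is a transaction of order $N_r$, then Lemma~\ref{lem:grow} gives a heavy strip of width $r+1$ and length $\ell_{r+1}\ge2w+1$. By the maximality of $r$ it has a vacant rail. By Lemma~\ref{lem:shift}, a segment of its first rail is dispensable.

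Otherwise $I_0$ includes a $D$-local interval of size $m_rD$, where $D\le\ell_1$. At least $F\ge2r(2rD)^{2r}$ paths of $\zQ$ start in its central zone. They end in $Y$, which meets no window of $I_0$. By Lemma~\ref{lem:local}, a segment of $R_1$ is dispensable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pieces}]
Take $\theta^*,n,\mu$ from Theorem~\ref{thm:replace}, and let $c=kn(\mu+2)$. Let $\zL$ have minimum cost among the linkages equivalent to the given one. Write each of its paths as a concatenation of as few members of $\zP$ as possible, and call the vertices where consecutive members meet \emph{joints}. If there are $\nu$ joints, then $\zL$ has cost $k+\nu$.

Suppose that this cost exceeds $c$. Then some path of $\zL$ has at least $n(\mu+2)$ joints. Let $R$ be its subpath from the first joint to the last. Partition $R$ into subpaths $S_1,\dots,S_n$, each with at least $\mu$ joints among its internal vertices. By Theorem~\ref{thm:replace} some $S_i$ is $\mu$-dispensable. Let $\zL'$ be an equivalent linkage that shows this.

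A subpath of $\zL$ costs at most one more than the number of joints among its internal vertices. Each joint is internal to at most one of the subpaths of $\zL$ used to form $\zL'$, and the joints internal to $S_i$ are internal to none. Hence $\zL'$ has cost at most $\mu+(\nu-\mu)<k+\nu$, a contradiction.
\end{proof}

\section{Deriving the logspace algorithm}

To apply Theorem~\ref{thm:pieces} we need a complete path system that can be computed in logspace. We use freely the fact that a composition of a fixed number of logspace computable functions is logspace computable.

\begin{LE}\label{lem:menger}
For every $\theta$ there is a logspace algorithm that, given a graph $G$ and sets $X,Y\subseteq V(G)$ with $|X|=|Y|\le\theta$, outputs an $X$--$Y$ linkage or reports that there is none.
\end{LE}

\begin{proof}
Add a vertex $s$ adjacent to all of $X$ and a vertex $t$ adjacent to all of $Y$. We seek $|X|$ internally disjoint paths from $s$ to $t$. It suffices to show how, given $j<\theta$ such paths $Q_1,\dots,Q_j$, to find $j+1$ or to conclude that they do not exist.

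Let $K$ be the union of $Q_1,\dots,Q_j$ and $\{s,t\}$. A \emph{bridge} is an edge not in $K$ with both ends in $K$, or a component of the graph minus $V(K)$ together with its edges to $K$. Its \emph{attachments} are its vertices in $K$. By Theorem~\ref{thm:rei} we can, in logspace, list the bridges and their attachments in a fixed order. We can also find a path through a given bridge between two given attachments, with no internal vertex in $K$.

We maintain a vertex $f_i$ of $Q_i$ for each $i$, initially $s$. A vertex is \emph{open} if it is $s$ or lies on some $Q_i$ strictly before $f_i$. A bridge is \emph{useful} if it has an open attachment, and also an attachment that is $t$ or lies on some $Q_i$ strictly after $f_i$. In each round we take the first useful bridge $B$, and let $u(B)$ be its first open attachment. If $t$ is an attachment of $B$, we stop. Otherwise we move each $f_i$ forward to the last attachment of $B$ on $Q_i$, if that attachment is after $f_i$. Then $B$ is never useful again. The state consists of $j$ vertices and a counter, so any round can be recomputed in logspace.

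Suppose that at some stage no bridge is useful. Let $z_i=f_i$ if $f_i\ne s$, and otherwise let $z_i$ be the second vertex of $Q_i$. On any path from $s$ to $t$, the first vertex of $K$ after the last open vertex is one of $z_1,\dots,z_j$. So $j+1$ internally disjoint paths do not exist.

Suppose instead that we stop with a bridge $B_1$, and put $v_1=t$. Given $B_p$ with $u(B_p)\ne s$, let $Q_i$ be the path containing $u(B_p)$. Let $B_{p+1}$ be the bridge of the earlier round in which $u(B_p)$ became open, and let $v_{p+1}$ be the position of $f_i$ after that round. Let $I_p$ be the subpath of $Q_i$ from $u(B_p)$ to $v_{p+1}$. It has at least one edge, and it lies between the positions of $f_i$ before and after that round. The sequence ends with a bridge $B_p$ such that $u(B_p)=s$. The rounds involved are distinct, so the bridges $B_p$ are distinct and the paths $I_p$ are edge-disjoint.

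Direct every $Q_i$ from $s$ to $t$. Delete the edges of all the paths $I_p$, and for each $p$ add a path through $B_p$ directed from $u(B_p)$ to $v_p$. Deleting $I_p$ isolates its internal vertices. It removes an outgoing edge at its first vertex and an incoming edge at its last vertex, and the added paths replace exactly these two edges. So every vertex other than $s$ and $t$ has equal in-degree and out-degree, at most one, while $s$ has out-degree $j+1$ and in-degree zero. Following the edges from $s$ gives the required paths.

To test whether an edge is present, we run through $B_1,B_2,\dots$, storing only the number of the current round. Thus the paths can be output in logspace.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\theta^*$ and $c$ be as in Theorem~\ref{thm:pieces}. Let $\zP$ consist of all paths with at most one edge, and all subpaths of the paths output by Lemma~\ref{lem:menger} for the pairs $X,Y$ with $|X|=|Y|\le\theta^*$. This is a $\theta^*$-complete path system. A member of $\zP$ is named by its two ends and, if needed, the sets $X$ and $Y$. Its edges can be computed from its name in logspace.

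Run through all lists of at most $c$ names. For each list, test whether the union of the named paths has, for every $i$, a component that is a path with ends $s_i$ and $t_i$. This can be done by walking from $s_i$ and checking degrees. If some list passes the test, output these components; they form a solution. If the instance has a solution, then some list passes the test by Theorem~\ref{thm:pieces}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
For (i), discard the pairs whose two vertices are equal. Try all choices of a first and a last edge for each remaining path, and solve the resulting disjoint paths problem in the line graph.

To find a subdivision of $H$, try all choices of its branch vertices. For each edge of $H$, choose either an edge of $G$ to represent it, or the first and last internal vertices of the path that represents it. What remains is a disjoint paths problem with at most $|E(H)|$ paths in $G$ minus the branch vertices. A graph has an $H$ minor if and only if it contains a subdivision of one of finitely many graphs depending only on $H$. This proves (ii).

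Finally, every minor-closed class is defined by finitely many excluded minors~\cite{RS20}, so (iii) follows from (ii).
\end{proof}

\end{document}
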